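\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\e}{\varepsilon}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title{The zeta function of a binary form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how far the series $\sum|F(x,y)|^{-s}$ attached to an integral
binary form $F$ can be continued, when $F$ is not a multiple of a power of a
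linear or quadratic form. The series is always meromorphic for $\re s>0$.
It is meromorphic on $\C$ if every real root of $F$ is rational or quadratic.
In all other cases the imaginary axis is a natural boundary. The proof writes
the series as a Laplace transform of regularized lattice sums along the
geodesic rays that end at the real roots.
\end{abstract}

\maketitle

\section{Introduction}
We solve the problem of meromorphic continuation for the zeta function of an
integral binary form of degree at least three. The continuation that always
exists is described in \S1.1. In \S1.2 we say exactly when one can go further.

The obstruction is stated as Theorem \ref{boundaryintro}. It is deduced from
Theorem \ref{main}, which allows real coefficients and is the principal result
of the paper. Some consequences are listed in \S1.3, and \S1.4 describes the
remaining sections.

\subsection{The right half-plane}
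Let $F\in\Z[x,y]$ be a form of degree $d$. \emph{Throughout the introduction,
$F$ is not a constant multiple of a power of a linear or quadratic form.}
Thus $d\geq3$. Put
\begin{equation}\label{Z}
Z_F(s)=\sum_{\xi\in\Z^2,\ F(\xi)\neq0}|F(\xi)|^{-s}.
\end{equation}
The series converges when $\re s$ is large. A \emph{real root} of $F$ is a
point $\theta=x/y$ of $\mathbb{P}^1(\R)$ at which $F$ vanishes; the point
$\infty$ counts as rational.

For irreducible $F$, Mahler \cite{M2} proved
\begin{equation}\label{mahler}
\#\{\xi\in\Z^2:|F(\xi)|\leq X\}=A_FX^{2/d}+O(X^{1/(d-1)}),
\end{equation}
where $A_F$ is the area of the region $|F|\leq1$. This continues $Z_F$ to
$\re s>1/(d-1)$, with a simple pole at $2/d$ of residue $2A_F/d$.

\begin{thm}\label{contintro}
The function $Z_F$ extends meromorphically to $\re s>0$. Its poles there lie
among $2/d$ and the numbers $1/(d-m)$, where $m$ is the multiplicity of a
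rational root of $F$. If every real root of $F$ is rational or quadratic, then
$Z_F$ extends meromorphically to $\C$.
\end{thm}

This is the easier half of our results. The function $|F|^{-s}$ is cut into
smooth homogeneous pieces, supported on sectors that shrink towards the real
roots. The sum of each piece over $\Z^2$ has a meaning for all $s\neq2/d$, and
Roth's theorem allows us to add up these sums when $\re s>0$.

\subsection{The natural boundary}
We call the imaginary axis a \emph{natural boundary} of a function meromorphic
on $\re s>0$ if no point of the axis has a neighborhood to which the function
extends meromorphically.

\begin{thm}\label{boundaryintro}
If $F$ has a real root of degree at least three over $\Q$, then the imaginary
axis is a natural boundary of $Z_F$.
\end{thm}

The two theorems together give:

\begin{cor}
$Z_F$ is meromorphic on $\C$ if and only if every real root of $F$ is rational
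or quadratic. For irreducible $F$, this happens if and only if $F$ is definite.
\end{cor}

The boundary can arise in two ways. If a real root has unbounded partial
quotients, it is produced by the good rational approximations to that root. If
the partial quotients of all the roots are bounded, it is produced by their
lack of periodicity. It is not known, for any algebraic number of degree at
least three, whether its partial quotients are bounded, so both cases must be
treated. In each of them one also has to exclude cancellation between
different roots. We do this by positivity: of a Fourier transform in the first
case, and of a second variation in the other.

For definite forms, continuation to $\C$ goes back to Mellin and to Mahler
\cite{M1}. Their work has been extended to large classes of polynomials in
several variables by Sargos \cite{S}, Lichtin \cite{L} and Essouabri \cite{E}.
The hypotheses of these papers exclude a line of real zeros running through
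the region of summation. For indefinite forms, one obtains a half-plane of
continuation from (\ref{mahler}) or from its later refinements, for which see
the survey \cite{EGS}. To our knowledge the maximal domain of $Z_F$ had not
been determined for any form with a real root of degree at least three.

The nearest classical analogue is the series
$\sum(\{n\theta\}-\frac12)n^{-s}$. Hecke \cite{H} continued it to $\C$ for
quadratic $\theta$, and we use units as he did. Hardy and Littlewood \cite{HL}
found a natural boundary when the irrationality exponent of $\theta$ exceeds
two, a condition that no algebraic number satisfies. Our way of detecting a
boundary is the method of renormalized right limits, due to Agmon \cite{A}
and developed further by Breuer and Simon \cite{BS}. The translation of
Diophantine properties into properties of orbits of lattices is that of Dani
\cite{D}.

\subsection{Examples}\mbox{}

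\noindent\textbf{Example 1.} \emph{The series $\sum|x^3-2y^3|^{-s}$ is
holomorphic on $\re s>0$ apart from a simple pole at $2/3$, and the imaginary
axis is its natural boundary.}

The same holds for every irreducible cubic form. In particular it holds for
$\sum[\mathcal{O}_K:\Z[\omega]]^{-s}$, where $K$ is a cubic field and $\omega$
runs over the nonzero elements of $\mathcal{O}_K/\Z$, since this is the zeta
function of the index form of $K$.

\smallskip
\noindent\textbf{Example 2.} \emph{Let $F$ be irreducible with a real root.
When the count in \textup{(\ref{mahler})} is smoothed, the error term becomes
$O(X^{\e})$ for every $\e>0$. It is not $O(X^{-\delta})$ for any $\delta>0$.}

The precise statement is Proposition \ref{smooth}.

\smallskip
\noindent\textbf{Example 3.} \emph{Let $P=(x^4-2y^4)^2+x^2+y^2$. Then
$\sum_{x,y\geq1}P(x,y)^{-s}$ is meromorphic on $\re s>0$, and the imaginary
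axis is its natural boundary.}

This is Proposition \ref{inhom}. So the theorem of Mellin and Mahler does not
extend to all polynomials in two variables that have integer coefficients, are
positive away from the origin, and tend to infinity on $\R^2$.

\subsection{}
Section 2 contains the estimates that we need for the sum of a homogeneous
function over a lattice. Theorem \ref{contintro} is proved in Section 3.
In Section 4 we state Theorem \ref{main} and show what a continuation across
the axis would imply. This is shown to be impossible in Section 5 for
unbounded partial quotients, and in Section 6 for bounded ones. The last
section deals with Examples 2 and 3.

We always write $\sigma=\re s$. The letter $\xi$ is kept for points of $\Z^2$;
all other points of the plane are written $v=(U,Y)$. A prime on a sum over a
lattice means that the origin is omitted.

\section{Lattice sums of homogeneous functions}
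\subsection{Lattices}
A lattice will mean a lattice of covolume one in $\R^2$, and $\LL$ is the
space of all of them. Put
\[
g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad
N_\alpha=\begin{pmatrix}1&\alpha\\0&1\end{pmatrix},\qquad\text{so that}\quad
g_tN_\alpha g_{-t}=N_{e^{2t}\alpha}.
\]
If $v_0$ is a shortest nonzero vector of $L\in\LL$, the \emph{height} of $L$
is $H(L)=\max(1,|v_0|^{-1})$. It is a continuous function on $\LL$, and the
sets $\{H\leq M\}$ are compact by Mahler's criterion.

Write $H=H(L)$. We have $|v_0|\ll1$, and $L\smallsetminus\Z v_0$ lies on lines
parallel to $v_0$, at distances $j/|v_0|$ from the origin, $j\geq1$. So the
points of $L\smallsetminus\Z v_0$ have length $\gg1$, and $O(R^2)$ of them have
length at most $R$. At most $2RH$ nonzero multiples of $v_0$ have length at
most $R$. No nonzero vector is shorter than $1/H$. Summing dyadically, we
obtain for all $A>0$
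\begin{equation}\label{count}
\sideset{}{'}\sum_{v\in L}(1+r|v|)^{-A-3}\ll_A
\frac Hr\Big(1+\frac rH\Big)^{-A}\qquad(r\geq1).
\end{equation}

We use the Fourier transform
$\wh\phi(v)=\int\phi(v')e^{2\pi i\det(v',v)}\,dv'$. It commutes with the
action of $\SL_2(\R)$, and the Poisson formula reads
\begin{equation}\label{poisson}
\sum_{v\in L}\phi(rv)=r^{-2}\sum_{v\in L}\wh\phi(v/r)\qquad(L\in\LL,\ r>0).
\end{equation}

\subsection{The regularized sum}
A \emph{function of degree $-z$} is an even $C^\infty$ function $f$ on
$\R^2\smallsetminus\{0\}$ with $f(rv)=r^{-z}f(v)$ for $r>0$. We denote by
$\|f\|$ its $C^K$ norm on the annulus $1\leq|v|\leq2$. Here $K$ is
sufficiently large. In this section $K$, the exponent $A$ in Lemma \ref{basic}
and the implied constants depend on $z$ only through an upper bound for
$|\re z|$.

Fix $\psi\in C_c^\infty(1,2)$ with $\int_0^\infty\psi(r)\,dr/r=1$, and put
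$\phi(v)=f(v)\psi(|v|)$. Then
\begin{equation}\label{dilates}
f(v)=\int_0^\infty\phi(rv)r^{z-1}dr .
\end{equation}
For $z\neq2$ we define
\begin{equation}\label{E}
E(f,L)=\int_1^\infty\sideset{}{'}\sum_{v\in L}\phi(rv)\,r^{z-1}dr
+\int_1^\infty\sideset{}{'}\sum_{v\in L}\wh\phi(rv)\,r^{1-z}dr
+\frac{\wh\phi(0)}{z-2}.
\end{equation}
As a function of $L$ this is an Eisenstein series. The regularization of such
sums, their continuation in $z$ and their Poisson formula are known; see Nori
\cite{N} for arbitrary smooth homogeneous functions on $\R^k$. We use
Riemann's splitting (\ref{E}) because it displays the dependence on $L$.

\begin{lem}\label{basic}\mbox{}
\begin{enumerate}
\item If $\re z>2$, then $E(f,L)=\sum'_{v\in L}f(v)$.
\item The two integrals in \textup{(\ref{E})} are $O(\|f\|H(L)^A)$ for some
$A$. If $f$ and $z$ depend holomorphically on a parameter, so do these
integrals.
\item For $h$ in a fixed compact subset of $\SL_2(\R)$,
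\[E(f,hL)-E(f,L)\ll|h-1|\,\|f\|\,H(L)^A.\]
\end{enumerate}
\end{lem}
\begin{proof}
For (1), sum (\ref{dilates}) over $L$ and apply (\ref{poisson}) on the range
$r<1$. Both $\phi(v)$ and $\wh\phi(v)$ are $O(\|f\|(1+|v|)^{-A-3})$, so (2)
follows from (\ref{count}). By the mean value theorem, $\phi(hv)-\phi(v)$ and
$\wh\phi(hv)-\wh\phi(v)$ obey the same bound with an extra factor $|h-1|$. The
last term of (\ref{E}) does not depend on $L$, and we get (3).
\end{proof}

\subsection{Lattices of large height}
For $\re z<2$ and $v\neq0$, let
\[
\wt f(v)=\int_0^\infty\wh\phi(rv)\,r^{1-z}dr .
\]
This function is continuous, even, and homogeneous of degree $z-2$. When
$0<\re z<2$, both $f$ and $\wt f$ are locally integrable, and (\ref{dilates})
shows that $\wt f$ is the Fourier transform of $f$ as a tempered distribution.

\begin{lem}\label{cusp}
Let $|\re z|\leq1/2$, and let $v_0$ be a shortest nonzero vector of $L$. Then
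\[
E(f,L)=2\zeta(2-z)\wt f(v_0)+O(\|f\|H(L)).
\]
In particular $E(f,L)\ll\|f\|H(L)^{2-\re z}$.
\end{lem}
\begin{proof}
Take $\|f\|=1$. The first integral in (\ref{E}) is $O(H)$ by (\ref{count}),
and the last term is $O(1)$. In the second integral the points outside
$\Z v_0$ contribute $O(1)$, because their sum is $O(r^{-4})$. For the
multiples of $v_0$ we have, with absolute convergence,
\[
\int_0^\infty\sum_{k\neq0}\wh\phi(rkv_0)\,r^{1-z}dr=2\zeta(2-z)\wt f(v_0).
\]
The inner sum is $O(H/r)$ for all $r>0$. So the part $0<r<1$ of this integral
is $O(H)$.
\end{proof}

\section{Meromorphic continuation}
\subsection{Admissible forms}
From now on $F$ may have real coefficients, and $Z_F$ is still given by
(\ref{Z}). For a real root $\theta$ of multiplicity $m$, put $\kappa=d-2m$.

\begin{dfn}\label{adm}
A real binary form of degree $d\geq3$ is \emph{admissible} if
\\(a) every rational root has $m<d$, and
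\\(b) every irrational real root $\theta$ has $\kappa>0$, and for every $\e>0$
satisfies $|\theta-p/q|\gg_\e q^{-2-\e}$ for all fractions $p/q$.
\end{dfn}

The forms of the introduction are admissible. Indeed the inequality in (b)
holds for every irrational algebraic number by Roth's theorem \cite{R}. Also,
the conjugates of a root have the same multiplicity, so $\kappa\leq0$ at an
irrational root would make $F$ a multiple of a power of a quadratic form.

Let $F$ be admissible. If $F(\xi)\neq0$, then $|F(\xi)|\gg|\xi|^{\kappa-\e}$
near an irrational root, $|F(\xi)|\gg|\xi|^{d-m}$ near a rational root, and
$|F(\xi)|\gg|\xi|^d$ elsewhere. So (\ref{Z}) converges for large $\sigma$.

\subsection{Decomposition of $Z_F$}
For each real root $\theta$ choose $h_\theta\in\SL_2(\R)$ that carries the
line $x/y=\theta$ to the line $U=0$, and let $\Lambda_\theta=h_\theta\Z^2$.
For rational $\theta$ we take $h_\theta\in\SL_2(\Z)$. For quadratic $\theta$
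with conjugate $\theta'$ we take
\[
h_\theta(x,y)=\big(x-\theta y,\ (x-\theta'y)/(\theta-\theta')\big).
\]
Otherwise we take $h_\theta(x,y)=(x-\theta y,y)$.

Choose $\rho>0$ so small that the double cones
$h_\theta^{-1}\{|U|\leq\rho|Y|\}$ meet one another only at the origin. For
$|U|\leq\rho|Y|$ we have
\[
|F(h_\theta^{-1}v)|=c\,|U|^m|Y|^{d-m}q(U/Y),
\]
where $c>0$, and $q$ is a polynomial that is positive on $[-\rho,\rho]$ with
$q(0)=1$. Fix an even smooth function $\chi\geq0$ supported in
$\rho/2\leq|u|\leq\rho$, with
\begin{equation}\label{partition}
\int_{-\infty}^\infty\chi(e^{2t}u)\,dt=1\qquad(u\neq0).
\end{equation}
For $s\in\C$ and $0\leq\e\leq1$ define
\begin{equation}\label{f}
f_{s,\e}(U,Y)=\chi(U/Y)\,\big(c\,|U|^m|Y|^{d-m}q(\e U/Y)\big)^{-s}.
\end{equation}
The factor $\chi(U/Y)$ vanishes near both axes. So $f_{s,\e}$ is a function of
degree $-ds$, entire in $s$ and smooth in $\e$, and $\|f_{s,\e}\|$ grows
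polynomially on vertical strips. It has been chosen so that
\[
\chi(e^{2t}U/Y)\,|F(h_\theta^{-1}v)|^{-s}=e^{-\kappa ts}f_{s,e^{-2t}}(g_tv).
\]

The integral $\int_0^\infty\chi(e^{2t}u)\,dt$ equals $1$ for
$0<|u|\leq\rho/2$ and $0$ for $|u|\geq\rho$. If we integrate the last identity
over $t\geq0$ and subtract the results, for all $\theta$, from $|F|^{-s}$,
what remains vanishes near the roots. It is therefore a function $f^0_s$ of
degree $-ds$, entire in $s$. For large $\sigma$, Fubini's theorem and
Lemma \ref{basic}(1) give
\begin{equation}\label{decomp}
\begin{aligned}
Z_F(s)&=E(f_s^0,\Z^2)+\sum_\theta I_\theta(s),\\
I_\theta(s)&=\int_0^\infty e^{-\kappa ts}
E(f_{s,e^{-2t}},g_t\Lambda_\theta)\,dt .
\end{aligned}
\end{equation}
By Lemma \ref{basic}(2), $(ds-2)E(f_s^0,\Z^2)$ is entire and grows
polynomially on vertical strips.

\subsection{The contribution of one root}
\begin{prop}\label{oneroot}\mbox{}
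\begin{enumerate}
\item If $\theta$ is irrational, then $H(g_t\Lambda_\theta)=e^{o(t)}$ as
$t\to+\infty$. The integral for $(ds-2)I_\theta(s)$ converges for $\sigma>0$
to a holomorphic function, of polynomial growth on closed vertical strips
there.
\item If $\theta$ is quadratic, then $I_\theta$ is meromorphic on $\C$.
\item If $\theta$ is rational, then $I_\theta$ is meromorphic on $\C$, with
poles among $2/d$ and the points $(1-k)/(d-m)$, $k=0,1,2,\dots$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) By Definition \ref{adm}, every nonzero $v\in\Lambda_\theta$ has
$|U|\gg_\delta(1+|Y|)^{-1-\delta}$, for any $0<\delta<1$. If
$|Y|\geq e^{(1-\delta)t}$, then $|g_tv|\geq e^{-\delta t}$. If not, then
$|g_tv|\geq e^t|U|\gg_\delta1$. This proves the first assertion, and the rest
follows from Lemma \ref{basic}(2).

(2) Some totally positive unit $e^p>1$ of $\Q(\theta)$ preserves
$\Z+\Z\theta$. Our choice of $h_\theta$ gives
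$g_p\Lambda_\theta=\Lambda_\theta$. Expand
$f_{s,\e}=\sum_{k<J}\e^kf_s^{(k)}+\e^Jr_{s,\e}$ by Taylor's formula. The
$k$-th term contributes
\[
\frac1{1-e^{-(\kappa s+2k)p}}\int_0^pe^{-(\kappa s+2k)t}
E(f_s^{(k)},g_t\Lambda_\theta)\,dt
\]
to $I_\theta(s)$, and this is meromorphic on $\C$. The contribution of the
remainder is meromorphic for $\kappa\sigma>-2J$, and $J$ is arbitrary.

(3) Here $\Lambda_\theta=\Z^2$. The function $Y\mapsto f_{s,\e}(1,Y)$ is
smooth and has compact support. Let $\Phi_{s,\e}$ be its Fourier transform on
$\R$. For $d\sigma>2$, homogeneity and the Poisson formula in the second
coordinate give
\[
E(f_{s,\e},g_t\Z^2)=2e^{(2-ds)t}\sum_{a\geq1}a^{1-ds}\sum_{b\in\Z}
\Phi_{s,\e}(abe^{2t}).
\]
The terms with $b\neq0$ add up to an entire function of $s$. It is
$O(e^{-At})$ for every $A$, locally uniformly in $s$. So $I_\theta(s)$
differs by an entire function from
\[
2\zeta(ds-1)\int_0^\infty e^{2(1-(d-m)s)t}\,\Phi_{s,e^{-2t}}(0)\,dt .
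\]
It remains to expand $\Phi_{s,\e}(0)$ in powers of $\e$.
\end{proof}

Theorem \ref{contintro}, for all admissible forms, follows from (\ref{decomp})
and this proposition.

\begin{rem}\label{weights}
Suppose that $F$ has no rational root, and let $Q$ be a form of even degree
$k$. We have
$Q(h_\theta^{-1}g_{-t}v)=e^{kt}Q(h_\theta^{-1}(e^{-2t}U,Y))$. To treat
$\sum'Q(\xi)|F(\xi)|^{-s}$, we therefore multiply $f_{s,\e}$ by
$Q(h_\theta^{-1}(\e U,Y))$ and replace $e^{-\kappa ts}$ by
$e^{(k-\kappa s)t}$. The proof of part (1) then shows that this series is
meromorphic for $\sigma>\max_\theta k/\kappa$.
\end{rem}

\section{Right limits}
The theorem below is proved in this section and the next two.

\begin{thm}\label{main}
Let $F$ be an admissible form with a real root that is neither rational nor
quadratic. Then the imaginary axis is a natural boundary of $Z_F$.
\end{thm}

\subsection{Reduction to a Laplace transform}
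Let $\theta_1,\dots,\theta_r$ be the real roots that are neither rational nor
quadratic. The data attached to $\theta_j$ will carry the index $j$. Put
$I=\sum_jI_{\theta_j}$. By Proposition \ref{oneroot}, $Z_F-I$ is meromorphic
on $\C$. If the theorem is false, then, since poles are isolated, we have:

\smallskip
\noindent\textbf{Hypothesis (C).} \emph{There is an open disc $D$, centered on
the imaginary axis and contained in $|d\sigma|<1/2$, such that $I$ extends
from the right half of $D$ to a bounded holomorphic function on $D$.}
\smallskip

We assume (C) until the end of Section 6. Define a flow on $\LL^r$ by
\[
a_t(L_1,\dots,L_r)=(g_{t/\kappa_1}L_1,\dots,g_{t/\kappa_r}L_r).
\]
Let $\bL(t)=a_t(\Lambda_1,\dots,\Lambda_r)$, with components $L_j(t)$, and let
$H(t)=\max_jH(L_j(t))$. Then $H(t)$ is continuous, and $H(t)=e^{o(t)}$ as
$t\to+\infty$. A change of variable in (\ref{decomp}) gives, for $\sigma>0$,
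\begin{equation}\label{laplace}
I(s)=\int_0^\infty e^{-st}b(s,t)\,dt,\qquad
b(s,t)=\sum_j\kappa_j^{-1}E\big(f_{j,s,\e_j(t)},L_j(t)\big),
\end{equation}
where $\e_j(t)=e^{-2t/\kappa_j}$. By Lemma \ref{cusp},
\begin{equation}\label{bbound}
b(s,t)\ll H(t)^{2-d\sigma}\qquad(s\in D,\ t\geq0).
\end{equation}

\subsection{The two halves of a right limit}
The lemma that follows is a form of a lemma of M.~Riesz; compare
\cite[\S2]{BS}. The proposition adapts Agmon's theorem \cite{A} to an
integrand whose size depends on $s$.

\begin{lem}\label{riesz}
Let $\sigma_n\to0$ be real numbers. Let $A_n$ be holomorphic on $D$, with
$|A_n(s)|\leq C/|\sigma-\sigma_n|$. Then the sequence $A_n$ is locally
uniformly bounded on $D$.
\end{lem}
\begin{proof}
Only the points of the imaginary axis need attention. Take a closed rectangle
$[-\eta,\eta]+i[\tau_1,\tau_2]$ in $D$. The functions
$(s-\sigma_n-i\tau_1)(s-\sigma_n-i\tau_2)A_n(s)$ are uniformly bounded on its
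boundary once $|\sigma_n|<\eta/2$. Now apply the maximum principle.
\end{proof}

\begin{prop}\label{glue}
Let $T_n\to\infty$, let $0\leq\delta_n\to0$, and let $M_n$ satisfy
\begin{equation}\label{majorant}
H(t)\leq M_ne^{\delta_n(t-T_n)}\qquad\text{for all }t\geq0.
\end{equation}
Suppose that $M_n^{ds-2}\,b(s,T_n+t)\to\beta(s,t)$ for all $s\in D$ and
$t\in\R$. Then there is a holomorphic function on $D$ that equals
\[
\int_0^\infty e^{-st}\beta(s,t)\,dt\ \text{ for }\sigma>0,\qquad
-\int_{-\infty}^0e^{-st}\beta(s,t)\,dt\ \text{ for }\sigma<0.
\]
\end{prop}
\begin{proof}
Write $\beta_n(s,t)=M_n^{ds-2}b(s,T_n+t)$, and put
\[
\lambda_n=\sigma-\delta_n(2-d\sigma)=(1+d\delta_n)(\sigma-\sigma_n),
\qquad\sigma_n=\frac{2\delta_n}{1+d\delta_n}\geq0 .
\]
By (\ref{bbound}) and (\ref{majorant}),
\begin{equation}\label{dominate}
e^{-st}\beta_n(s,t)\ll e^{-\lambda_nt}\qquad(s\in D,\ t\geq-T_n).
\end{equation}
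Consider the holomorphic function on $D$ given by
\begin{equation}\label{An}
A_n(s)=M_n^{ds-2}e^{sT_n}I(s)-\int_{-T_n}^0e^{-st}\beta_n(s,t)\,dt .
\end{equation}
If $\sigma>\sigma_n$, then (\ref{laplace}) gives
$A_n(s)=\int_0^\infty e^{-st}\beta_n(s,t)\,dt\ll1/\lambda_n$.

Now let $\sigma<\sigma_n$. Taking $t=0$ in (\ref{majorant}) we see that
$M_n\geq e^{\delta_nT_n}$. So the first term of (\ref{An}) is
$O(e^{\lambda_nT_n})=O(1)$. The second is $O(1/|\lambda_n|)$ by
(\ref{dominate}). Thus Lemma \ref{riesz} applies.

For fixed $s\in D$ with $\sigma\neq0$, we have $\lambda_n\to\sigma$. The same
estimates and dominated convergence show that $A_n(s)$ tends to the
appropriate integral in the statement. Vitali's theorem completes the proof.
\end{proof}

\section{Unbounded orbits}
In this section $H(t)$ is assumed to be unbounded on $t\geq0$. We show that a
suitable right limit is governed by finitely many vectors, and that their
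contributions have the same sign.

\begin{lem}\label{positive}
Let $f_{s,0}$ be the function \textup{(\ref{f})} attached to an irrational
root. Let $v$ be a vector with both coordinates nonzero. Then
\[
G(s,v)=\int_{-\infty}^\infty e^{-\kappa ts}\,\wt f_{s,0}(g_tv)\,dt
\]
converges absolutely and locally uniformly on the half-plane $\sigma<1/d$.
For real $s$ with $0<s<1/d$, we have $G(s,v)>0$.
\end{lem}
\begin{proof}
The integrand is $O(e^{-\kappa t\sigma}|g_tv|^{d\sigma-2})$. This is
$O(e^{(2m\sigma-2)t})$ as $t\to+\infty$, and $O(e^{(2(d-m)\sigma-2)|t|})$ as
$t\to-\infty$. The convergence follows, as does the continuity of $G$ in $v$
away from the axes.

Let $0<s<1/d$. By (\ref{partition}),
\begin{equation}\label{unfold}
\int_{-\infty}^\infty e^{-\kappa ts}f_{s,0}(g_tv)\,dt
=c^{-s}|U|^{-ms}|Y|^{-(d-m)s}\qquad(UY\neq0).
\end{equation}
The integrand here is nonnegative, and the right side is locally integrable
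and tempered. A translation in $t$ shows that
$\int e^{-\kappa ts}|g_tv|^{ds-2}dt$ is a constant multiple of
$|U|^{(d-m)s-1}|Y|^{ms-1}$, which is also locally integrable and tempered. We
may therefore take Fourier transforms under the integral sign in
(\ref{unfold}).

For $0<a<1$, the Fourier transform of $|u|^{-a}$ on $\R$ is
$\gamma(a)|u|^{a-1}$, where
$\gamma(a)=\pi^{a-1/2}\,\Gamma(\frac{1-a}2)/\Gamma(\frac a2)>0$. Hence
\[
G(s,v)=c^{-s}\gamma(ms)\,\gamma((d-m)s)\,|U|^{(d-m)s-1}|Y|^{ms-1}
\]
for almost all $v$. By continuity this holds whenever $UY\neq0$.
\end{proof}

\begin{prop}\label{unbounded}
If $H(t)$ is unbounded, then \textup{(C)} is false.
\end{prop}
\begin{proof}
Let $\delta_n=1/n$. As $H(t)=e^{o(t)}$, the function $H(t)e^{-\delta_nt}$
attains its maximum on $t\geq0$ at some $T_n$. With $M_n=H(T_n)$, condition
(\ref{majorant}) holds. Since $M_n\geq H(t)e^{-\delta_nt}$ for every $t$, we
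have $M_n\to\infty$, and therefore $T_n\to\infty$.

Let $v_{j,n}$ be a shortest nonzero vector of $L_j(T_n)$. Then
$M_n|v_{j,n}|\geq1$, with equality for some $j$ when $n$ is large. Passing to
a subsequence, we find a nonempty set $S$ of indices such that $M_nv_{j,n}$
converges to a vector $v_j$ for $j\in S$, while $H(L_j(T_n))=o(M_n)$ for
$j\notin S$.

Fix $t\in\R$ and $j\in S$. By (\ref{majorant}),
$M_n|g_{t/\kappa_j}v_{j,n}|\geq e^{-\delta_nt}$ for large $n$. So
$|g_tv_j|\geq1$ for all $t$, and \emph{both coordinates of $v_j$ are nonzero}.
The vector $g_{t/\kappa_j}v_{j,n}$ is primitive and its length tends to zero,
so it is a shortest vector of $L_j(T_n+t)$ for large $n$.

We now apply Lemma \ref{cusp} to $M_n^{ds-2}b(s,T_n+t)$, for $s\in D$. The
error terms are $O(M_n^{d\sigma-1})=o(1)$. The indices $j\notin S$ also
contribute $o(1)$. By the homogeneity of $\wt f$, the limit exists and equals
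\[
\beta(s,t)=2\zeta(2-ds)\sum_{j\in S}\kappa_j^{-1}\,
\wt f_{j,s,0}(g_{t/\kappa_j}v_j).
\]
By Lemma \ref{positive}, each of the two integrals in Proposition \ref{glue}
is holomorphic on all of $D$. That proposition says that the two expressions
coincide. In other words
\[
2\zeta(2-ds)\sum_{j\in S}G_j(s,v_j)=0
\]
on $D$, and hence on the half-plane $\sigma<1/d$. But the left side is
positive for $0<s<1/d$.
\end{proof}

\section{Bounded orbits}
We now assume that $H(t)\leq M$ for all $t\geq0$. Let $\Omega\subset\LL^r$ be
the set of limit points of $\bL(t)$ as $t\to+\infty$. It is nonempty, compact,
and invariant under $a_t$. Choose a minimal nonempty closed invariant subset
$\Omega_0\subset\Omega$.

If $v$ is a nonzero vector in a component of a point of $\Omega$, then
$|g_tv|\geq1/M$ for all $t\in\R$. Therefore
\begin{equation}\label{product}
|UY|\geq1/(2M^2).
\end{equation}
For $\alpha\in\R^r$ and $\bL\in\LL^r$ we write
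$N_\alpha\bL=(N_{\alpha_1}L_1,\dots,N_{\alpha_r}L_r)$.

\subsection{Two limit points with the same past}
The first lemma is modelled on the proof of Szeg\H{o}'s theorem in
\cite[\S5]{BS}. It is the only step that needs the roots $\theta_j$ to be
non-quadratic.

\begin{lem}\label{pair}
There are $\bL\in\Omega_0$ and $0\neq\alpha\in\R^r$ with
$N_\alpha\bL\in\Omega$.
\end{lem}
\begin{proof}
Take $\bL^0\in\Omega_0$ and $t_n\to\infty$ with $\bL(t_n)\to\bL^0$. For large
$n$ we may write
\[
L_j(t_n)=N_{\alpha_{j,n}}B_{j,n}L_j^0,
\]
where $\alpha_{j,n}\to0$, and $B_{j,n}\in\SL_2(\R)$ is lower triangular and
tends to $1$.

Suppose that $\alpha_{1,n}=0$ for infinitely many $n$. For two such indices
$n$ and $n'$, the lower triangular matrix
\[
g_{-t_{n'}/\kappa_1}\,B_{1,n'}B_{1,n}^{-1}\,g_{t_n/\kappa_1}
\]
preserves $\Lambda_1$ and the line $U=0$. It is not scalar when $t_{n'}-t_n$
is large. Conjugating by $h_{\theta_1}$, we get a non-scalar element of
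$\SL_2(\Z)$ that fixes $\theta_1$. Then $\theta_1$ is rational or quadratic, a
contradiction.

So for large $n$ there is $\tau_n>0$ with
$\max_je^{2\tau_n/\kappa_j}|\alpha_{j,n}|=1$. Conjugation by $g_\tau$, for
$\tau>0$, fixes the diagonal of a lower triangular matrix and shrinks its
remaining entry. Hence
\[
L_j(t_n+\tau_n)=N_{\alpha'_{j,n}}B'_{j,n}\,g_{\tau_n/\kappa_j}L_j^0,
\qquad\max_j|\alpha'_{j,n}|=1,\qquad B'_{j,n}\to1 .
\]
Pass to a subsequence along which $a_{\tau_n}\bL^0\in\Omega_0$ and the
$\alpha'_{j,n}$ converge.
\end{proof}

\subsection{An identity}
For $UY\neq0$, put
\[
\ell_j(v)=\log\big(c_j|U|^{m_j}|Y|^{d-m_j}\big).
\]

\begin{lem}\label{identity}
Assume \textup{(C)}. If both $\bL$ and $N_\alpha\bL$ belong to $\Omega$, then
for every $w\in C_c^\infty(\R)$
\[
\sum_j\sideset{}{'}\sum_{v\in L_j}
\Big(w\big(\ell_j(N_{\alpha_j}v)\big)-w\big(\ell_j(v)\big)\Big)=0,
\]
and the series converges absolutely.
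\end{lem}
\begin{proof}
Put $B(s,\bL)=\sum_j\kappa_j^{-1}E(f_{j,s,0},L_j)$. If $T_n\to\infty$ and
$\bL(T_n)\to\bL$, then $b(s,T_n+t)\to B(s,a_t\bL)$ by Lemma \ref{basic}. So
Proposition \ref{glue}, with $\delta_n=0$ and $M_n=M$, applies to every point
of $\Omega$. Its conclusion therefore holds for the difference
\[
\Delta(s,t)=B(s,a_tN_\alpha\bL)-B(s,a_t\bL).
\]
The polar terms in (\ref{E}) cancel, so $\Delta$ is entire in $s$. Locally
uniformly in $s$ it is bounded for $t\geq0$. For $t\leq0$ it is
$O(e^{2t/(d-2)})$, by Lemma \ref{basic}(3) and the inequality
$\kappa_j\leq d-2$. Thus $\int_{-\infty}^0e^{-st}\Delta(s,t)\,dt$ is
holomorphic for $\sigma<2/(d-2)$, a region that contains $D$. It follows that
\begin{equation}\label{vanish}
\int_{-\infty}^\infty e^{-st}\Delta(s,t)\,dt=0
\end{equation}
on the right half of $D$, and hence for $0<\sigma<2/(d-2)$.

Now take $2/d<\sigma<2/(d-2)$. Here the regularized sums are ordinary sums,
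and the left side of (\ref{vanish}) is
\[
\sum_j\int_{-\infty}^\infty e^{-\kappa_jts}\sideset{}{'}\sum_{v\in L_j}
\big(f_{j,s,0}(g_tN_{\alpha_j}v)-f_{j,s,0}(g_tv)\big)\,dt .
\]
All the lattices that occur have height at most $M$. So the inner sum, taken
with absolute values, is $O(1)$ for $t\geq0$. For $t\leq0$ its general term is
$O(e^{2t}|g_tv|^{-d\sigma})$, and the sum is $O(e^{2t})$. We may thus
integrate term by term. Formula (\ref{unfold}) holds for all $s$, and it
applies by (\ref{product}). We obtain the absolutely convergent identity
\begin{equation}\label{dirichlet}
\sum_j\sideset{}{'}\sum_{v\in L_j}
\big(e^{-s\ell_j(N_{\alpha_j}v)}-e^{-s\ell_j(v)}\big)=0 .
\end{equation}

Let $k_{j,v}$ be the indicator function of the interval from $\ell_j(v)$ to
$\ell_j(N_{\alpha_j}v)$, signed by its orientation. The general term of
(\ref{dirichlet}) is $-s\int e^{-su}k_{j,v}(u)\,du$. Absolute convergence at
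the real point $\sigma$ says that $k=\sum k_{j,v}$ converges absolutely in
$L^1(e^{-\sigma u}du)$. By (\ref{dirichlet}), the Fourier transform of
$e^{-\sigma u}k(u)$ is zero. So $k=0$ almost everywhere, and the lemma is the
equation $\int kw'=0$.
\end{proof}

\subsection{The second variation}
Moving the pair of Lemma \ref{pair} backwards in time makes $\alpha$ small,
and we can then expand the above identity in powers of $\alpha$. The terms of
first order have both signs and might cancel. Those of second order cannot.
The next lemma justifies the expansion.

\begin{lem}\label{moments}
Fix $C$. As $v$ runs over the nonzero vectors of $L_j$ with
$\ell_j(v)\leq C$, the ratio $|Y/U|$ and the sum $\sum|Y/U|$ are bounded,
uniformly in $\bL\in\Omega$. Consequently, for $k\geq1$,
\[
\mu_{j,k}(\bL)=\sideset{}{'}\sum_{v\in L_j}(Y/U)^k\,\delta_{\ell_j(v)}
\]
is a locally finite signed measure on $\R$. For $w\in C_c(\R)$, the integral
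$\int w\,d\mu_{j,k}(\bL)$ is continuous in $\bL\in\Omega$.
\end{lem}
\begin{proof}
We drop the index $j$. Since $e^{\ell(v)}=c|UY|^m|Y|^\kappa$, the conditions
$\ell(v)\leq C$ and (\ref{product}) bound $|Y|$. They therefore bound
$|Y/U|=Y^2/|UY|$.

If also $e^{2n}\leq|U/Y|<e^{2n+2}$, then the coordinates of $g_{-n}v$ are
comparable, and $\ell(g_{-n}v)\leq C+\kappa n$. So
$|g_{-n}v|\ll e^{\kappa n/d}$. As $H(g_{-n}L)\leq M$, there are
$O(e^{2\kappa n/d})$ such vectors. They contribute $O(e^{-2n(1-\kappa/d)})$ to
$\sum|Y/U|$, and $\kappa<d$. So the sum is bounded, and the part of it coming
from outside a large compact set is uniformly small. The continuity follows.
\end{proof}

\begin{prop}\label{bounded}
If $H(t)$ is bounded, then \textup{(C)} is false.
\end{prop}
\begin{proof}
Take $\bL$ and $\alpha$ from Lemma \ref{pair}, and fix $w\in C_c^\infty(\R)$.
For $T>0$, Lemma \ref{identity} applies to $a_{-T}\bL$, with $\alpha_j$
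replaced by $\alpha_j(T)=e^{-2T/\kappa_j}\alpha_j$. We have
\[
\ell_j(N_{\alpha_j(T)}v)=\ell_j(v)+m_j\log|1+\alpha_j(T)Y/U| .
\]
In a nonzero term of the identity, one of the vectors $v$ and
$N_{\alpha_j(T)}v$ has $\ell_j\leq C$, where $C$ depends only on $w$. By
Lemma \ref{moments}, the ratio $|Y/U|$ is bounded for that vector. For large
$T$ it is then bounded for both, and $\ell_j(v)\leq C+1$.

With $\partial=d/du$, Taylor's formula gives, uniformly in $u$ for small
$\eta$,
\[
w(u+m\log(1+\eta))-w(u)=\sum_{k=1}^{2d}\eta^k\binom{m\partial}{k}w(u)
+O(|\eta|^{2d+1}).
\]
For $\lambda>0$ define a function on $\Omega$ by
\[
\Psi_\lambda(\bL')=\sum_{(j,k):\ 2k/\kappa_j=\lambda}\alpha_j^k
\int\binom{m_j\partial}{k}w\;d\mu_{j,k}(\bL').
\]
It is continuous by Lemma \ref{moments}. Only finitely many $\lambda\leq4$
occur, and they involve only $k<2d$. Insert Taylor's formula into the identity
of Lemma \ref{identity}, and use Lemma \ref{moments} to bound the sum of the
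remainders. We get
\begin{equation}\label{expansion}
\sum_{\lambda\leq4}e^{-\lambda T}\,\Psi_\lambda(a_{-T}\bL)=o(e^{-4T})
\qquad(T\to+\infty).
\end{equation}

For the least $\lambda$ that occurs, this shows that
$\Psi_\lambda(a_{-T}\bL)\to0$. By minimality, every point of $\Omega_0$ is a
limit point of $a_{-T}\bL$. So $\Psi_\lambda$ vanishes on $\Omega_0$. As the
orbit of $\bL$ lies in $\Omega_0$, this term drops out of (\ref{expansion}).
Repeating the argument, we find that $\Psi_\lambda(\bL)=0$ for every
$\lambda\leq4$.

Let $\kappa=d-2m$ be the largest $\kappa_j$ with $\alpha_j\neq0$, and take
$\lambda=4/\kappa$. If $\alpha_j\neq0$ and $2k/\kappa_j=\lambda$, then either
$k=1$, or else $k=2$ and $m_j=m$. So the equation $\Psi_\lambda(\bL)=0$ has
the form
\begin{equation}\label{final}
\frac{m^2}2\int w''\,d\nu+\int w'\,d\nu_1=0,\qquad
\nu=\sum_{j:\ \kappa_j=\kappa}\alpha_j^2\,\mu_{j,2}(\bL).
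\end{equation}
Here $\nu_1$ is a locally finite signed measure. Neither $\nu$ nor $\nu_1$
depends on $w$, so (\ref{final}) holds for all $w\in C_c^\infty(\R)$.

The measure $\nu$ is a nonempty sum of positive point masses. Let $u_0$ be one
of its atoms. Choose $w_0\in C_c^\infty(\R)$ with $w_0''(0)=1$, and put
$w(u)=\eta^2w_0((u-u_0)/\eta)$ in (\ref{final}). Letting $\eta\to0$ we obtain
$\nu(\{u_0\})=0$, a contradiction.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{boundaryintro}}
Propositions \ref{unbounded} and \ref{bounded} show that (C) is false in every
case. This proves Theorem \ref{main}. The forms of the introduction are
admissible, as we saw in \S3.1, so Theorem \ref{boundaryintro} follows.\qed

\section{Two applications}
\subsection{The smoothed count}
For $W\in C_c^\infty(0,\infty)$, let $W^*(s)=\int_0^\infty W(u)u^{s-1}du$.
This is an entire function, rapidly decreasing on vertical strips.

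\begin{prop}\label{smooth}
Let $F\in\Z[x,y]$ be an irreducible form of degree $d\geq3$ with a real root,
and let $0\neq W\in C_c^\infty(0,\infty)$. Put
\[
R(X)=\sum_{\xi\in\Z^2}W(|F(\xi)|/X)-\tfrac2dA_FW^*(2/d)X^{2/d}.
\]
Then $R(X)=O(X^\e)$ as $X\to\infty$, for every $\e>0$. There is no $\delta>0$
for which $R(X)$ equals a finite linear combination of functions
$X^a(\log X)^k$, with $a\in\C$ and integers $k\geq0$, up to $O(X^{-\delta})$.
\end{prop}
\begin{proof}
The sum over $\xi$ equals $\frac1{2\pi i}\int W^*(s)Z_F(s)X^s\,ds$, taken over
a vertical line far to the right. By (\ref{decomp}) and
Proposition \ref{oneroot}(1), we may move the line to $\sigma=\e$. The only
pole crossed is the simple pole at $2/d$, whose residue is given by
(\ref{mahler}). This proves the bound.

For $\sigma>0$, the integral $\int_1^\infty R(X)X^{-s-1}dX$ differs from
$W^*(s)Z_F(s)$ by a function meromorphic on $\C$. An expansion of the stated
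kind would continue this integral, and hence $Z_F$, meromorphically to
$\sigma>-\delta$. That contradicts Theorem \ref{boundaryintro}.
\end{proof}

\subsection{A positive polynomial}
\begin{prop}\label{inhom}
Let $P=(x^4-2y^4)^2+x^2+y^2$. Then $\sum_{x,y\geq1}P(x,y)^{-s}$ is meromorphic
for $\sigma>0$, and the imaginary axis is its natural boundary.
\end{prop}
\begin{proof}
Write $P=F+Q$, with $F=(x^4-2y^4)^2$ and $Q=x^2+y^2$. The real roots of $F$
are $\pm2^{1/4}$, and both have $\kappa=4$. By \S3.1,
$F(\xi)\gg|\xi|^3$, so $Q(\xi)/F(\xi)\ll|\xi|^{-1}$. Hence, locally uniformly
in $s$,
\[
P(\xi)^{-s}=\sum_{k=0}^{6}\binom{-s}{k}Q(\xi)^kF(\xi)^{-s-k}
+O\big(F(\xi)^{-\sigma}|\xi|^{-7}\big).
\]
The sum of the remainders over $\xi\neq0$ is holomorphic for $\sigma>-1/2$. By
Remark \ref{weights}, the sum of the $k$-th terms is meromorphic for
$\sigma+k>k/2$. Therefore $\sum'P(\xi)^{-s}-Z_F(s)$ is meromorphic for
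$\sigma>-1/2$. Finally,
\[
\sideset{}{'}\sum_{\xi\in\Z^2}P(\xi)^{-s}=4\sum_{x,y\geq1}P(x,y)^{-s}
+2\sum_{x\geq1}(x^8+x^2)^{-s}+2\sum_{y\geq1}(4y^8+y^2)^{-s}.
\]
The last two series are meromorphic on $\C$, as one sees by the binomial
expansion. Theorems \ref{contintro} and \ref{boundaryintro} now give the
result.
\end{proof}

\end{document}
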